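\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{flemma}[lemma]{Fundamental Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{convention*}{Convention}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\F}{\mathfrak F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Inn}{\mathrm{Inn}_c}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hocolim}{\operatorname*{hocolim}}

\title{The Mather--Thurston theorem for singular foliations}
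\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Mather--Thurston theorem for every singular foliation: the classifying space of flat bundles with holonomy in the group of inner symmetries maps acyclically to a space of formal flat connections. The homology of this discrete group is therefore built from local data. A leaf of dimension $p$ contributes the sections of a fibration with $p$-connected fibre, and a closed leaf gives a long exact sequence. No assumption is made on the singularities, and the proof applies as well to all Lie algebroids and Poisson manifolds.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $M$ be a manifold of dimension $n$ and $G$ the identity component of its group of compactly supported diffeomorphisms. Flat connections on trivial $M$-bundles are classified by the homotopy fibre $\overline{BG}$ of $BG^\delta\to BG$, where $G^\delta$ is $G$ made discrete. The theorem of Mather and Thurston \cite{Mat,Thu} states that a natural map
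\begin{equation}\label{eq:MT}
\overline{BG}\longrightarrow \Gamma_c\big(M;\overline{B\Gamma}_n\big)
\end{equation}
is a homology isomorphism. The target is the space of compactly supported sections of a bundle over $M$ whose fibre is Haefliger's space \cite{Hae} of germs of flat connections at one point. Thus the global holonomy of a flat bundle is, as far as homology can see, assembled from germs. Much of what is known about discrete groups of diffeomorphisms rests on this fact.

Let now $\F$ be a singular foliation on $M$, that is, a locally finitely generated module of vector fields closed under the Lie bracket \cite{Her,AS}. The flows of its compactly supported, time-dependent elements form the group $\Inn(\F)$ of \emph{inner symmetries}. Laurent-Gengoux and Ryvkin \cite{LR}, extending work of Dazord \cite{Daz}, define the holonomy of a singular leaf by means of connections that are tangent to a singular foliation. Over a cube such a connection can be made flat \cite{LR}. Over a general base, flat connections are governed by the discrete group of inner symmetries, and one is led to the following.

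\begin{question}
Is the homology of the discrete group $\Inn(\F)$ assembled from germs? If so, what does a singular leaf contribute to it?
\end{question}

The map \eqref{eq:MT} has been studied by several methods. Segal \cite{Seg} and McDuff \cite{McD1} used homology fibrations, and McDuff extended the theorem to volume preserving diffeomorphisms \cite{McD2}. Meigniez \cite{Mei} gave a geometric proof. Kupers \cite{Kup} and Nariman \cite{Nar} obtained it from general homological $h$-principles, and Nariman treated contactomorphisms and PL homeomorphisms. In all these settings the geometry is the same at every point, and the proofs use this: discs can be moved and shrunk, or the local model is known to be highly connected. Neither is true of a singular foliation. Its germ may change from leaf to leaf, the set of singular points may be any closed set, and a point may be fixed by all symmetries.

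We show that the answer is nevertheless positive. A \emph{formal flat connection} over a manifold $X$ is a flat $\F$-valued connection over the larger base $X\times M$, with fibre $M$, defined only near $X\times(\hbox{diagonal})$. When $\F$ consists of all vector fields, this is a Haefliger structure on $X\times M$ with normal bundle $TM$. For every locally closed subset $Z\subset M$, genuine and formal flat connections along $Z$, with compact support, form spaces $\cP(Z)$ and $\cH(Z)$, and $\cP(M)=\overline{B\Inn(\F)}$. Our main result, Theorem \ref{thm:main}, says that the comparison map
\begin{equation}\label{eq:intro}
c\colon \cP(Z)\longrightarrow \cH(Z)
\end{equation}
is \emph{acyclic for every singular foliation and every $Z$}. In particular it is an isomorphism in homology, and $\cH(Z)$ is a plus construction of $\cP(Z)$. The same proof covers the sections of any Lie algebroid and the functions on any Poisson manifold.

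The spaces $\cH(Z)$ form a sheaf up to homotopy, and we identify this sheaf along each leaf $L$ (Theorem \ref{thm:leaf}). It consists of the sections of a fibration $\cE_L\to L$. The fibre is $(\dim L)$-connected and depends only on $\dim L$ and on the transverse singular foliation. For a closed leaf we obtain a long exact sequence
\begin{equation}\label{eq:les}
\dots\to\pi_k\cH(M\setminus L)\to\pi_k\cH(M)\to\pi_k\Gamma_c(L;\cE_L)\to\pi_{k-1}\cH(M\setminus L)\to\cdots
\end{equation}
which separates the contribution of $L$ from that of its complement. We do not compute the homotopy groups of the fibre beyond the stated range.

Section \ref{sec:one} contains the proof of the main result. The definition of $\cH$ follows Gromov's diagonal construction \cite{Gro}, which is used for stratified spaces in \cite{MjS}. The use of homology fibrations and of disjoint supports goes back to \cite{MS,Seg,McD1}. Our Fundamental Lemma \ref{lem:fund} is in the spirit of Weiss's lemma on microfibrations \cite{Wei}, and microflexibility of flat bundles is also the starting point of \cite{Kup}. What replaces homogeneity is an induction on slices by parallel hyperplanes, which need not be adapted to the leaves in any way. In Section \ref{sec:two} we pass to the discrete group, describe the contribution of a leaf, and discuss particular cases.

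\begin{convention*}
Spaces are simplicial sets, and their homotopy invariants are those of their realizations. A map is \emph{acyclic} if its homotopy fibres have the integral homology of a point. Such maps are stable under finite products, filtered colimits and homotopy base change. They induce isomorphisms in homology, for all local systems on the target, and are onto on $\pi_1$; see \cite{HH}. We write $I=[0,1]$.
\end{convention*}

\section{A homological $h$-principle for flat connections}\label{sec:one}

\subsection{Flat connections}

\subsubsection{Lie sheaves and their connections}

\begin{definition}
A \emph{Lie sheaf} on $M$ is a locally finitely generated sheaf of $C^\infty$-submodules $\fa\subset\Gamma(E)$, closed under the bracket, where $E\to M$ is a Lie algebroid or a Jacobi line bundle \cite{Kir}.
\end{definition}

In both cases there is a differential operator $\rho$ of order at most one, from sections of $E$ to vector fields, which preserves brackets and satisfies
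$$[a,fa']=f[a,a']+\rho(a)(f)\,a' .$$
The vector fields $\rho(a)$, $a\in\fa$, generate a singular foliation. Its leaves are called the leaves of $\fa$.

\begin{example}
For $E=TM$, Lie sheaves are singular foliations. For a general Lie algebroid they are the singular subalgebroids of \cite{Zam}, including $\Gamma(E)$ itself. The functions on a Poisson manifold form a Lie sheaf, and $\rho(a)$ is then the Hamiltonian vector field of $a$.
\end{example}

We fix a Lie sheaf $\fa$. Let $X$ be a manifold. A \emph{section of $\fa$ with parameters in $X$}, on an open subset of $X\times M$, is locally a finite sum $\sum f_i(x,m)a_i(m)$ with $f_i$ smooth and $a_i\in\fa$. Such sections are stable under the bracket, taken for fixed $x$, and under derivatives in $x$.

\begin{definition}
A \emph{connection over $X$}, on an open subset of $X\times M$, is a form $\theta=\sum\theta_j\,dx^j$ whose coefficients are sections of $\fa$ with parameters in $X$. It is \emph{flat} if
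$$\Omega_{jk}:=\partial_j\theta_k-\partial_k\theta_j+[\theta_j,\theta_k]=0\qquad\hbox{for all }j,k.$$
We denote by $\mathcal C_X$ the sheaf on $X\times M$ of flat connections.
\end{definition}

Flat connections pull back along smooth maps $X'\to X$. Every connection over a one-dimensional base is flat, and a sum of flat connections with disjoint supports is flat. The only analysis we need is the following lemma.

\begin{lemma}\label{lem:transport}
Let $b$ be a section of $\fa$ with parameters $(x,t)\in X\times I$, vanishing for $m$ outside a compact set, and let $\varphi_{x,t}$ be the flow of the time-dependent vector field $\rho(b)$. Let $O\subset X\times M$ be open and $\widetilde O=\{(x,t,\varphi_{x,t}(m)):(x,m)\in O\}$.
\begin{enumerate}
\item The equation $\partial_ts+[b,s]=s'$ has a unique solution $s$ on $\widetilde O$ with given value at $t=0$. If $s'$ and this value are sections of $\fa$ with parameters, then so is $s$.
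\item For every flat connection $\theta$ on $O$, there is a unique flat connection $\Theta$ over $X\times I$, defined on $\widetilde O$, with $\Theta|_{t=0}=\theta$ and $\Theta(\partial_t)=b$.
\end{enumerate}
Near an integral curve of $\partial_t+\rho(b)$, the connection $\Theta$ depends only on $b$ near that curve and on $\theta$ near its origin.
\end{lemma}

\begin{proof}
The operator $D=\partial_t+[b,\cdot\,]$ is a derivation over the vector field $\partial_t+\rho(b)$. So $Ds=s'$ is a linear ordinary differential equation along its integral curves. If $a_i$ are local generators of $\fa$, then $Da_i=\sum c_{ij}a_j$ with smooth $c_{ij}$. Hence the equation can be solved locally in the form $s=\sum f_ia_i$. Covering an integral curve by finitely many such domains and using uniqueness gives the first item.

For the second item, the components of the curvature involving $dt$ vanish if and only if $D\Theta_j=\partial_jb$ for all $j$. This determines $\Theta$ and gives the last assertion. The Jacobi identity then gives $D\Omega_{jk}=0$. Since $\Omega_{jk}=0$ at $t=0$, the connection $\Theta$ is flat.
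\end{proof}

\subsubsection{Genuine and formal flat connections}

Let $\Delta^k\subset\R^k$ be the standard simplex. A \emph{smooth map} $\Delta^j\to\Delta^k$ is a germ along $\Delta^j$ of a smooth map $\R^j\to\R^k$ sending $\Delta^j$ into $\Delta^k$. Simplices and smooth maps form a category $\mathbf D$, and a presheaf on $\mathbf D$ is in particular a simplicial set. Families over $\Delta^j\times I$ that are natural in $\Delta^j$ give simplicial homotopies.

\begin{definition}
Let $Z\subset M$ be locally closed, and $\delta(Z)=\{(m,m):m\in Z\}\subset M\times M$. The spaces of \emph{genuine} and of \emph{formal flat connections} along $Z$ are the presheaves on $\mathbf D$ given by
$$\cP(Z)_k=\Gamma_c\big(\Delta^k\times Z,\ \mathcal C_{\R^k}\big),\qquad
\cH(Z)_k=\Gamma_c\big(\Delta^k\times\delta(Z),\ \mathcal C_{\R^k\times M}\big).$$
They are pointed by the zero connection. The \emph{comparison map} $c\colon\cP(Z)\to\cH(Z)$ is the pull-back along the projection $\R^k\times M\to\R^k$.
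\end{definition}

Here $\Gamma_c$ denotes compactly supported sections of the restricted sheaf. Thus a simplex is a \emph{germ} along the indicated set. We write $(u,\beta,m)$ for the points of $\R^k\times M\times M$, so that $(u,\beta)$ lies in the base and $m$ in the fibre.

Both $\cP$ and $\cH$ admit restriction to closed subsets and extension by zero from open subsets. They send a finite disjoint union of open subsets to a product. Their value on $Z$ is the colimit of their values on the relatively compact open subsets of $Z$. They are also \emph{continuous}: if $Y$ is the intersection of a decreasing sequence of closed subsets $Y_i\subset Z$, the value on $Y$ is the colimit of the values on the $Y_i$.

\begin{lemma}\label{lem:easy}
\begin{enumerate}
\item The space $\cP(Z)$ is connected. If $Y\subset Z$ is closed, then $\pi_1\cP(Z)\to\pi_1\cP(Y)$ is onto.
\item If $Z$ is a point, $c$ is a homotopy equivalence.
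\end{enumerate}
\end{lemma}

\begin{proof}
A connection over a point is zero, so $\cP(Z)$ has a single vertex. An edge of $\cP(Y)$ extends to an edge of $\cP(Z)$ after multiplication by a cut-off function on $M$, since flatness is automatic over $\Delta^1$. If $Z=\{m\}$, restriction to $\beta=m$ is a left inverse of $c$. It is a homotopy inverse, by pull-back along $\beta\mapsto m+t(\beta-m)$ in a chart.
\end{proof}

\subsection{Restriction to a closed subset}

Throughout this subsection, $Z$ is locally closed and relatively compact in $M$, and $Y\subset Z$ is closed. We consider the compact sets
$$K=\overline Z,\qquad C=Y\cup(K\setminus Z),\qquad\hbox{so that } K\setminus C=Z\setminus Y.$$
Extending by zero, we regard connections along $Z$ and $Y$ as connections along $K$ and $C$.

\subsubsection{The formal side}

Let $p\colon\cE\to\cB$ be a map of presheaves on $\mathbf D$ and $\sigma\in\cB_k$. Denote by $\cE_\sigma$ the simplicial set whose $j$-simplices are the pairs $(f,e)$, with $f\colon\Delta^j\to\Delta^k$ smooth, $e\in\cE_j$ and $p(e)=f^*\sigma$. For $x\in\Delta^k$, the \emph{fibre over $x$} is the subset where $f$ is the constant germ $x$. The $\cE_\sigma$ form a diagram on the category $\mathbf D/\cB$ of simplices of $\cB$.

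\begin{lemma}\label{lem:hocolim}
The map $p$ is naturally weakly equivalent to the projection of $\hocolim_\sigma\cE_\sigma$ to the nerve of $\mathbf D/\cB$.
\end{lemma}

\begin{proof}
Fix $e\in\cE_j$. The category of pairs $(\sigma,f)$ with $f^*\sigma=p(e)$ has the initial object $(p(e),\mathrm{id})$. So the map $\hocolim\cE_\sigma\to\cE$ is a map of bisimplicial sets which is a weak equivalence for each $j$. The same holds for $\cE=\cB$, and $\cB_\sigma$ is the smooth singular complex of $\Delta^k$, which is contractible.
\end{proof}

For the restriction maps $\cP(Z)\to\cP(Y)$ and $\cH(Z)\to\cH(Y)$, we write $P_\sigma$ and $H_\sigma$ in place of $\cE_\sigma$.

\begin{proposition}\label{prop:formal}
For $\sigma\in\cH(Y)_k$ and $x\in\Delta^k$, the inclusion into $H_\sigma$ of the fibre over $x$ is a weak equivalence. Consequently
$$\cH(Z\setminus Y)\longrightarrow\cH(Z)\longrightarrow\cH(Y)$$
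is a homotopy fibre sequence.
\end{proposition}

\begin{proof}
Choose a representative of $\sigma$. The space $H_\sigma$ is the increasing union, over the small compact neighborhoods $N$ of $C$, of the subsets where $\theta=f^*\sigma$ along $\Delta^j\times\delta(K\cap N)$. Fix $N$, and a function $\chi\colon M\to I$ supported in $\Int N$ and equal to $1$ near $C$. For such a simplex $(f,\theta)$, define a formal flat connection over $\Delta^j\times I$ as follows. For $\beta\notin\operatorname{supp}\chi$ it is $\theta$. For $\beta\in\Int N$ it is the pull-back of $\sigma$ along
$$(u,t,\beta)\longmapsto\big(f(u)+t\chi(\beta)(x-f(u)),\ \beta\big).$$
The two definitions agree on the overlap. They deform the subset into the fibre over $x$, and the deformation is stationary on that fibre. This proves the first assertion.

It follows that all the arrows of the diagram $\sigma\mapsto H_\sigma$ are weak equivalences. By Lemma \ref{lem:hocolim} and the lemma in Quillen's proof of Theorem B \cite[\S1]{Qui}, the homotopy fibre over the zero vertex is $H_0=\cH(Z\setminus Y)$.
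\end{proof}

\subsubsection{The genuine side}

For $\sigma\in\cP(Y)_k$, every fibre of $P_\sigma$ is equal to $\cP(Z\setminus Y)$, since the pull-back of $\sigma$ by a constant map is zero. Let $\iota_x\colon\cP(Z\setminus Y)\to P_\sigma$ be the inclusion of the fibre over $x$. We shall show that it is an isomorphism in homology. To allow twisted coefficients we need the condition
\begin{equation}\label{eq:star}
\pi_1\cP(W)\to\pi_1\cH(W)\hbox{ is onto for every open subset }W\subset Z\setminus Y.\tag{$*$}
\end{equation}

\begin{flemma}\label{lem:fund}
Let $\sigma\in\cP(Y)_k$ and let $\Lambda$ be a local system of abelian groups on $H_{c\sigma}$, pulled back to $P_\sigma$ by $c$. Assume that $\Lambda$ is constant or that \eqref{eq:star} holds. Then, for every $x_0\in\Delta^k$, the map $\iota_{x_0}$ is an isomorphism in homology with coefficients in $\Lambda$.
\end{flemma}

\begin{proof}
Represent $\sigma$ on a neighborhood of $\Delta^k\times N_0$, where $N_0$ is a compact neighborhood of $C$ in $M$. Choose compact neighborhoods $N_{i+1}\subset\Int N_i$ of $C$ with intersection $C$. For $U\subset\Delta^k$ open, let $P_i(U)\subset P_\sigma$ consist of the simplices $(f,\theta)$ such that $f(\Delta^j)\subset U$ and $\theta=f^*\sigma$ along $\Delta^j\times(K\cap N_i)$. Put
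$$F_i=\cP(K\setminus N_i),\qquad h_i(x)=H_q(F_i;\iota_x^*\Lambda)$$
for a fixed degree $q$. Then $P_\sigma$ is the increasing union of the $P_i(\Delta^k)$, and $\cP(Z\setminus Y)$ is that of the $F_i$. We call the maps induced by these inclusions \emph{natural}. For $i<j$, an \emph{$(i,j)$-cut-off} is a function on $M$ supported in $\Int N_i$ and equal to $1$ near $N_j$.

\medskip\noindent
{\bf Local retractions.} Fix $i$ and $x$, an $(i,i+1)$-cut-off $\chi$, and a convex neighborhood $U$ of $x$. Let $(f,\theta)$ be a simplex of $P_i(U)$. Extend $\theta$ by $f^*\sigma$ to a germ along $\Delta^j\times(K\cup N_i)$. Put
$$\widetilde f(u,t)=(1-t)f(u)+tx,\qquad b=\chi\cdot(\widetilde f^*\sigma)(\partial_t).$$
The flow of $\rho(b)$ preserves $K\cup N_i$. So Lemma \ref{lem:transport} extends $\theta$ to a flat connection $\Theta$ along $\Delta^j\times I\times(K\cup N_i)$ with $\Theta(\partial_t)=b$.

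Since $\partial_t\widetilde f=x-f(u)$, the field $\rho(b)$ is bounded by a constant times the diameter of $U$. The constant does not depend on the simplex. For $U$ small, every integral curve that meets $N_{i+1}$ therefore stays in the interior of $\{\chi=1\}$, and so $\Theta=\widetilde f^*\sigma$ along $N_{i+1}$. The pairs $(\widetilde f,\Theta)$ define a homotopy from the inclusion $P_i(U)\to P_{i+1}(U)$ to a map with values in $\iota_x(F_{i+1})$. It is stationary on $\iota_x(F_i)$, where $b=0$. Hence for all small convex $U\ni x$ there is a homomorphism
\begin{equation}\label{eq:r}
r\colon H_q(P_i(U);\Lambda)\to h_{i+1}(x)\quad\hbox{such that $\iota_{x*}\circ r$ and $r\circ\iota_{x*}$ are the natural maps.}
\end{equation}

\medskip\noindent
{\bf Transport between fibres.} An \emph{$(i,j)$-edge} is an edge $(\gamma,\chi\cdot\gamma^*\sigma)$ of $P_\sigma$, where $\gamma$ is a segment in $\Delta^k$, say from $x$ to $y$, and $\chi$ is an $(i,j)$-cut-off. For a simplex $\theta$ of $F_i$, the sum $\theta+\chi\cdot\gamma^*\sigma$ is flat, because the supports are disjoint. These sums form a homotopy between $\iota_x$ and $\iota_y$, as maps $F_i\to P_j(U)$, for any $U$ containing $\gamma$. The homotopy identifies the local systems $\iota_x^*\Lambda$ and $\iota_y^*\Lambda$ on $F_i$. It thus gives an isomorphism
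$$T\colon h_i(x)\to h_i(y),\qquad\hbox{with }\iota_{y*}T=\iota_{x*}\hbox{ in }H_q(P_j(U);\Lambda).$$
The same edge gives isomorphisms at all levels $i'\le i$, and they commute with the natural maps. We compose these isomorphisms and their inverses along chains of edges. We claim:
\begin{equation}\label{eq:loop}
\hbox{for a closed chain of $(i,j)$-edges at $x$ and $a\in h_i(x)$, $\ Ta$ and $a$ have the same image in $h_j(x)$.}
\end{equation}
If $\Lambda$ is constant, $T$ is the identity. Otherwise, let $H^{ij}\subset H_{c\sigma}$ consist of the simplices $(f,\eta)$ with $\eta=f^*c\sigma$ along $K\cap N_j$ and $\eta=0$ along $K\setminus\Int N_i$. Addition gives a map $F_i\times H^{ij}\to H_{c\sigma}$. The image of our chain under $c$ is a loop in $H^{ij}$, and $T$ depends only on its homotopy class.

Apply Proposition \ref{prop:formal} to the compact set $K$ and its closed subset $(K\cap N_j)\cup(K\setminus\Int N_i)$. It shows that $H^{ij}$ is weakly equivalent to its fibre over $x$, which is $\cH(W)$ for $W=K\cap(\Int N_i\setminus N_j)$. By \eqref{eq:star}, the loop is homotopic to a loop in $\cP(W)$. Now the addition map $F_i\times\cP(W)\to H_{c\sigma}$ factors through $\iota_x(F_j)$. So $T$ is induced by a self-homotopy of the inclusion $F_i\to F_j$, and \eqref{eq:loop} follows.

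\medskip\noindent
{\bf Comparison with a constant system.} For $U$ convex, open and non-empty, define
$$e_i=\iota_{y*}\circ T\colon\ h_i(x_0)\longrightarrow H_q(P_{i+2}(U);\Lambda),$$
where $y\in U$ and $T$ is the transport along a chain of $(i,i+2)$-edges from $x_0$ to $y$. By \eqref{eq:loop}, $e_i$ does not depend on the chain. It does not depend on $y$ either, since two points of $U$ are joined by an edge over $U$. So it is natural in $U$. An $(i+1,i+2)$-edge can be used for both $e_i$ and $e_{i+1}$, so the $e_i$ commute with the natural maps.

Fix $i$ and $x$, and take $U\ni x$ so small that \eqref{eq:r} holds at level $i+2$. We show that
\begin{equation}\label{eq:shift}
\hbox{the natural maps }\operatorname{coker}e_i\to\operatorname{coker}e_{i+4}\hbox{ and }\ker e_i\to\ker e_{i+4}\hbox{ are zero.}
\end{equation}
By \eqref{eq:r}, the image of $H_q(P_{i+2}(U);\Lambda)$ in $H_q(P_{i+5}(U);\Lambda)$ lies in $\iota_{x*}h_{i+3}(x)$. This is the image of $e_{i+3}$, which settles the cokernels. Next let $e_i(a)=\iota_{x*}Ta=0$. By \eqref{eq:r}, $Ta$ maps to zero in $h_{i+3}(x)$. Let $T'$ be the transport along an $(i+3,i+4)$-edge from $x$ to $x_0$. Then $T'Ta$ maps to zero in $h_{i+3}(x_0)$. By \eqref{eq:loop}, it has the same image as $a$ in $h_{i+4}(x_0)$. This settles the kernels.

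\medskip\noindent
{\bf From local to global.} Write $A^\vee=\operatorname{Hom}(A,\mathbb Q/\mathbb Z)$. Let $\mathcal R^q_i$ be the sheaf on $\Delta^k$ associated with
$$U\longmapsto H^q(P_i(U);\Lambda^\vee)=H_q(P_i(U);\Lambda)^\vee .$$
There is a Leray spectral sequence, natural in $i$,
$$H^s(\Delta^k;\mathcal R_i^q)\Longrightarrow H^{s+q}(P_i(\Delta^k);\Lambda^\vee).$$
It is constructed exactly as for singular cochains. The sheafified cochains are fine, and their global sections compute the abutment by barycentric subdivision. Subdivision is available because simplices can be pulled back by all affine maps.

The $e_i$ give a morphism from the tower $(\mathcal R^q_{i+2})_i$ to the tower of constant sheaves $(h_i(x_0)^\vee)_i$. By \eqref{eq:shift}, any four consecutive transition maps in its kernel or cokernel have zero composite on every stalk. So it is a pro-isomorphism. Since $\Delta^k$ is contractible, the towers $H^s(\Delta^k;\mathcal R^q_i)$ are pro-zero for $s>0$, and pro-isomorphic to $h_i(x_0)^\vee$ for $s=0$. By the spectral sequence, $e_i^\vee\colon H^q(P_{i+2}(\Delta^k);\Lambda^\vee)\to h_i(x_0)^\vee$ is a pro-isomorphism. For $U=\Delta^k$ we have $e_i=\iota_{x_0*}$. Passing to inverse limits, we find that the dual of
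$$\iota_{x_0*}\colon H_q(\cP(Z\setminus Y);\Lambda)\to H_q(P_\sigma;\Lambda)$$
is an isomorphism. As $\mathbb Q/\mathbb Z$ is an injective cogenerator, $\iota_{x_0*}$ is one too.
\end{proof}

Let $\cP'(Z,Y)$ be the homotopy fibre of $\cP(Z)\to\cP(Y)$. By Proposition \ref{prop:formal}, $c$ induces a map of homotopy fibre sequences
\begin{equation}\label{eq:square}
\begin{array}{ccccc}
\cP'(Z,Y)&\longrightarrow&\cP(Z)&\longrightarrow&\cP(Y)\\
\downarrow&&\downarrow&&\downarrow\\
\cH(Z\setminus Y)&\longrightarrow&\cH(Z)&\longrightarrow&\cH(Y).
\end{array}
\end{equation}

\begin{proposition}\label{prop:genuine}
The map $\cP(Z\setminus Y)\to\cP'(Z,Y)$ is an isomorphism in integral homology. If \eqref{eq:star} holds, it is an isomorphism with coefficients in every local system pulled back from $\cH(Z\setminus Y)$.
\end{proposition}

\begin{proof}
We follow the usual argument for homology fibrations \cite{MS}. Let $B$ be the nerve of $\mathbf D/\cP(Y)$ and $\widetilde B\to B$ a Kan fibration with $\widetilde B$ contractible. By Lemma \ref{lem:hocolim} and Proposition \ref{prop:formal}, the left vertical arrow of \eqref{eq:square} is represented by
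$$\widetilde B\times_B\hocolim P_\sigma\longrightarrow\widetilde B\times_B\hocolim H_{c\sigma}.$$
Let $\Lambda$ be a local system on the target. Filtering by the skeleta of $\widetilde B$ gives a spectral sequence with $E^2_{s,q}=H_s(\widetilde B;H_q(P_\sigma;\Lambda))$, converging to the homology of the source. An arrow of the diagram, given by a smooth map $f$, sends $\iota_x$ to $\iota_{f(x)}$. By the Fundamental Lemma it is an isomorphism in homology. So the coefficients form a local system on the contractible space $\widetilde B$, and the spectral sequence collapses to the homology of $P_0=\cP(Z\setminus Y)$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
For every Lie sheaf on a manifold $M$, in particular for every singular foliation, and for every locally closed subset $Z\subset M$, the comparison map
$$c\colon\cP(Z)\longrightarrow\cH(Z)$$
is acyclic.
\end{theorem}

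\begin{proof}
By passing to a colimit, we may assume $Z$ relatively compact. Embed $M$ in $\R^n$ for some $n$, with coordinates $y_1,\dots,y_n$. Let $\cZ_d$ be the class of relatively compact, locally closed subsets of $M$ on which $y_{d+1},\dots,y_n$ are constant. We prove the theorem for $\cZ_d$ by induction on $d$. The case $d=0$ is Lemma \ref{lem:easy}. Assume it for $\cZ_{d-1}$.

For $Z\in\cZ_d$, the \emph{slices} $Z\cap\{y_d=s\}$ belong to $\cZ_{d-1}$. A \emph{system of walls} is a union $Y$ of slices at heights $s_0<\dots<s_l$, with $Z\subset\{s_0\le y_d\le s_l\}$. Its \emph{mesh} is $\max(s_i-s_{i-1})$. Put
$$Z^i=Z\cap\{s_{i-1}\le y_d\le s_i\},\qquad Y^i=Y\cap Z^i .$$
We shall use three facts repeatedly.
\begin{enumerate}
\item[(a)] The map $c$ is acyclic for $Y$ and for each $Y^i$, since these are finite disjoint unions of slices. Moreover $Y^i$ is open and closed in $Y$.
\item[(b)] We have $\cP(Z\setminus Y)=\prod_i\cP(Z^i\setminus Y^i)$, and likewise for $\cH$. The projections are induced by restriction to the $Z^i$.
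\item[(c)] A homotopy or homology class that is trivial on every slice is trivial on every $Z^i$, as soon as the mesh is small enough. This follows from continuity and the compactness of $y_d(\overline Z)$.
\end{enumerate}
Each of the following steps is proved for all $Z\in\cZ_d$ before we go on to the next one.

\medskip\noindent
{\bf The space $\cH(Z)$ is connected.} Let $\theta\in\pi_0\cH(Z)$. It is trivial on each slice, hence on each $Z^i$ for a suitable $Y$. As $\cH(Y)$ is connected, Proposition \ref{prop:formal} lifts $\theta$ to an element $(\theta_i)\in\prod\pi_0\cH(Z^i\setminus Y^i)$. By (a) and Lemma \ref{lem:easy}, the map $\pi_1\cH(Z^i)\to\pi_1\cH(Y^i)$ is onto. So only the trivial element of $\pi_0\cH(Z^i\setminus Y^i)$ becomes trivial in $\pi_0\cH(Z^i)$. Hence all the $\theta_i$ are trivial, and so is $\theta$.

\medskip\noindent
{\bf The map $c$ is onto on $H_1$.} Let $R(Z)$ be the cokernel of $c$ on $H_1$. All the spaces being connected, it is the first relative homology group of $c$. Let $Y$ be a system of walls. Pull back the lower row of \eqref{eq:square} to $\cP(Y)$. By (a), this does not change the homology of its total space. The relative Serre spectral sequence over $\cP(Y)$ and Proposition \ref{prop:genuine} then give a natural isomorphism
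$$R(Z)\simeq H_0\big(\cP(Y);R(Z\setminus Y)\big).$$
The same formula holds for each pair $(Z^i,Y^i)$. By (b), $R(Z\setminus Y)=\bigoplus R(Z^i\setminus Y^i)$. By naturality, $\pi_1\cP(Y)$ acts on the $i$-th summand through its quotient $\pi_1\cP(Y^i)$. Therefore restriction is an isomorphism $R(Z)\simeq\bigoplus R(Z^i)$. By (c), $R(Z)=0$.

\medskip\noindent
{\bf The map $c$ is onto on $\pi_1$.} Let $\Pi=\pi_1\cH(Z)$, and let $\Pi_0\subset\Pi$ be the image of $\pi_1\cP(Z)$. We call its elements genuine. For $V\subset Z$ open, let $\Pi_V$ be the image of $\pi_1\cH(V)$. By Proposition \ref{prop:formal}, it is the kernel of restriction to $Z\setminus V$. If $V$ and $V'$ are disjoint, then $\Pi_V$ and $\Pi_{V'}$ commute, since $\cH(V\cup V')=\cH(V)\times\cH(V')$.

Let $\gamma\in\Pi$. Its restriction to each slice is genuine. As in (c), its restriction to each $Z^i$ is genuine if the mesh of $Y$ is small enough. Let $V$ be any open neighborhood of such a $Y$. Then $Z\setminus V$ is the disjoint union of the closed sets $Z^i\setminus V$, so the restriction of $\gamma$ to it is genuine. By Lemma \ref{lem:easy}, it is also the restriction of an element of $\Pi_0$. Thus
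\begin{equation}\label{eq:thin}
\gamma\in\Pi_0\cdot\Pi_V .
\end{equation}

Now let $\gamma,\gamma'\in\Pi$. Take two systems of walls at disjoint sets of heights, both fine enough for $\gamma$ and $\gamma'$. Take neighborhoods $V,V'$ of them with disjoint closures in $Z$. For $g\in\Pi_0$, Lemma \ref{lem:easy} gives $g_1\in\Pi_0$ which is trivial on $\overline V$ and agrees with $g$ on $\overline{V'}$. Then $g=g_1g_2$ with $g_2\in\Pi_0$ trivial on $\overline{V'}$. The element $g_1$ commutes with $\Pi_V$, so \eqref{eq:thin} gives $\gamma g_1\gamma^{-1}\in\Pi_0$. Using $V'$ instead gives $\gamma g_2\gamma^{-1}\in\Pi_0$. Hence $\Pi_0$ is normal. Modulo $\Pi_0$, the element $\gamma$ lies in $\Pi_V$ and $\gamma'$ lies in $\Pi_{V'}$, so they commute. Thus $\Pi/\Pi_0$ is abelian. It is therefore equal to $R(Z)$, which is zero.

\medskip\noindent
{\bf The map $c$ is acyclic.} Let $\Phi(Z)$ be the homotopy fibre of $c$. By the previous steps it is connected, and \eqref{eq:star} holds for all pairs in $\cZ_d$. Suppose that the theorem fails in $\cZ_d$. Let $k\ge1$ be the least degree such that $H_k(\Phi(Z))\ne0$ for some $Z\in\cZ_d$, and let $Y$ be a system of walls in this $Z$. Diagram \eqref{eq:square} gives a homotopy fibre sequence
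$$\Phi'\longrightarrow\Phi(Z)\longrightarrow\Phi(Y),$$
where $\Phi'$ is the homotopy fibre of $\cP'(Z,Y)\to\cH(Z\setminus Y)$.

By Proposition \ref{prop:genuine}, the map $\cP(Z\setminus Y)\to\cP'(Z,Y)$ is still a homology isomorphism after pull-back to the universal cover of $\cH(Z\setminus Y)$. Over this simply connected base, the lowest non-zero relative homology group of the fibres would survive in the relative Serre spectral sequence. So $\Phi(Z\setminus Y)\to\Phi'$ is a homology isomorphism. In particular $\Phi'$ has no reduced homology in degrees less than $k$. Since $\Phi(Y)$ is acyclic, the Serre spectral sequence gives
$$H_k(\Phi(Z))\simeq H_0\big(\Phi(Y);H_k(\Phi(Z\setminus Y))\big).$$
The same holds for each pair $(Z^i,Y^i)$. By (b), the K\"unneth formula and the minimality of $k$, we have $H_k(\Phi(Z\setminus Y))=\bigoplus H_k(\Phi(Z^i\setminus Y^i))$. The group $\pi_1\Phi(Y)$ acts on the $i$-th summand through its quotient $\pi_1\Phi(Y^i)$. So restriction is an isomorphism
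$$H_k(\Phi(Z))\simeq\bigoplus_iH_k(\Phi(Z^i))$$
for every system of walls. By (c), this group is zero, a contradiction.
\end{proof}

\begin{corollary}\label{cor:MV}
The space $\cH(Z)$ is the plus construction of $\cP(Z)$ with respect to a perfect normal subgroup of $\pi_1\cP(Z)$. These plus constructions have the following properties.
\begin{enumerate}
\item For $Y$ closed in $Z$, the sequence $\cH(Z\setminus Y)\to\cH(Z)\to\cH(Y)$ is a homotopy fibre sequence.
\item For $K_1,K_2$ compact, $\cH(K_1\cup K_2)$ is the homotopy fibre product of $\cH(K_1)$ and $\cH(K_2)$ over $\cH(K_1\cap K_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion holds for every acyclic map \cite{HH}. Item 1 is Proposition \ref{prop:formal}, followed by a colimit if $Z$ is not relatively compact. In item 2, all the spaces are connected, and the restrictions $\cH(K_1\cup K_2)\to\cH(K_1)$ and $\cH(K_2)\to\cH(K_1\cap K_2)$ have the same homotopy fibre $\cH(K_2\setminus K_1)$.
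\end{proof}

\section{Singular foliations and their leaves}\label{sec:two}

\subsection{The group of inner symmetries}

In this subsection $\fa=\F$ is a singular foliation. Let $G=\Inn(\F)$ be the group of time-one flows of compactly supported sections of $\F$ with a parameter $t\in I$. Let $S_kG$ be the set of germs along $\Delta^k$ of smooth families $u\mapsto g_u\in G$, with common compact support, such that
$$\theta_j=(\partial_jg_u)\circ g_u^{-1}$$
is a section of $\F$ with parameters for each $j$. Such a family is the product of a constant element of $G$ with a flow as in Lemma \ref{lem:transport}: integrate along the rays from a vertex. By the first item of that lemma, it preserves the sections of $\F$ with parameters. Hence $S_\bullet G$ is a simplicial group. It is the smooth singular complex of $G$, and we write $BG$ for its classifying space.

The form $\theta=\sum\theta_jdu^j$ is a flat connection. By the Frobenius theorem, every simplex of $\cP(M)$ arises in this way from a family $g$, unique up to right multiplication by a constant element. Therefore
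$$\cP(M)=S_\bullet G/G^\delta=\overline{BG},$$
and the homotopy quotient of $\cP(M)$ by $S_\bullet G$ is $BG^\delta$. The group $S_\bullet G$ also acts on $\cH(M)$, by pushing horizontal distributions forward along
$$(u,\beta,m)\longmapsto(u,g_u(\beta),g_u(m)).$$
The map $c$ is equivariant. Passing to homotopy quotients does not change its homotopy fibre, so Theorem \ref{thm:main} answers the first part of our question.

\begin{theorem}\label{thm:group}
For every singular foliation $\F$, with $G=\Inn(\F)$, the maps
$$\overline{BG}\longrightarrow\cH(M)\qquad\hbox{and}\qquad BG^\delta\longrightarrow\cH(M)_{hS_\bullet G}$$
are acyclic. In particular, the homology of the discrete group $G$ is that of a fibration over $BG$ with fibre $\cH(M)$.
\end{theorem}

\subsection{The contribution of a leaf}

We return to an arbitrary Lie sheaf. Formal connections can be moved along the leaves, even by motions that are not symmetries.

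\begin{lemma}\label{lem:move}
Let $K\subset M$ be compact. Let $b$ be a section of $\fa$ with parameters $(\beta,t)$, for $\beta$ near $K$ and $t\in I$, vanishing for $m$ outside a compact set. Let $\varphi_{\beta,t}$ be the flow of $\rho(b)$, and $\psi(\beta)=\varphi_{\beta,1}(\beta)$. Then $\cH(K)$ is isomorphic to the simplicial set of germs along
$$\Delta^k\times\{(\beta,\psi(\beta)):\beta\in K\}$$
of flat connections over $\R^k\times M$. The isomorphism commutes with restriction to compact subsets of $K$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:transport} with $x=(u,\beta)$, and send $\theta$ to $\Theta|_{t=1}$. Reversing time gives the inverse.
\end{proof}

\begin{definition}
The \emph{Haefliger space} of $\fa$ at $m\in M$ is $\cS_m=\cP(\{m\})$.
\end{definition}

It depends only on the germ of $\fa$ at $m$. For a singular foliation, the local splitting theorem \cite{Daz,AS} shows that it depends only on the dimension of the leaf through $m$ and on the germ of the transverse singular foliation.

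\begin{theorem}\label{thm:leaf}
Let $L$ be a leaf of dimension $p$ and $m\in L$. There is a fibration $\cE_L\to L$, with a section and with fibre $\cS_m$, such that:
\begin{enumerate}
\item For every compact submanifold with boundary $K\subset L$, the space $\cH(K)$ is weakly equivalent to the space of sections of $\cE_L$ over $K$, compatibly with restrictions.
\item If $L$ is embedded, there is an acyclic map $\cP(L)\to\Gamma_c(L;\cE_L)$. If $L$ is moreover closed, the sequence \eqref{eq:les} is exact.
\item If $B\subset L$ is the interior of an embedded closed $p$-disc, there is an acyclic map $\cP(B)\to\Omega^p\cS_m$.
\item The space $\cS_m$ is $p$-connected. For $p\ge1$, we have $\pi_{p+1}\cS_m\simeq H_1(\cP(B))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose compactly supported sections $a_1,\dots,a_p$ of $\fa$ such that the vectors $\rho(a_i)(m)$ form a basis of $T_mL$. The map sending $v\in\R^p$ to the image of $m$ by the time-one flow of $\sum v_i\rho(a_i)$ is a chart of $L$ near $m$. Extend its inverse to a smooth map $v(\beta)$ defined near $m$ in $M$. Let $D$ be a small closed $p$-disc around $m$ in $L$, which is convex in some chart of $M$.

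Apply Lemma \ref{lem:move} to $b=-\sum v_i(\beta)a_i$. Then $\psi(\beta)=m$ for all $\beta\in D$. So, for $K\subset D$ compact, $\cH(K)$ is the simplicial set of germs along $\Delta^k\times K\times\{m\}$. Let $x\in D$. The linear contraction of the variable $\beta$ to $x$ preserves both $D$ and $\{x\}$. It shows that restriction to $\beta=x$ is a homotopy equivalence from both $\cH(D)$ and $\cH(\{x\})$ to $\cP(\{m\})$. Hence
\begin{equation}\label{eq:const}
\cH(D)\longrightarrow\cH(\{x\})\simeq\cS_m\quad\hbox{is a weak equivalence for all }x\in D .
\end{equation}

On the compact subsets of the manifold $L$, the functor $\cH$ sends $\emptyset$ to a point, is continuous, and sends unions to homotopy fibre products (Corollary \ref{cor:MV}). Such functors are the same as sheaves of spaces on $L$ \cite[Theorem 7.3.4.9]{HTT}. On a manifold, equivalences of sheaves are detected on stalks \cite[\S7.2]{HTT}. So \eqref{eq:const} shows that this sheaf is constant on the interior of $D$. It is thus locally constant on the connected manifold $L$, and so it is the sheaf of sections of a fibration \cite[\S\S A.2, A.4]{HA}. The zero connection gives a section. This proves item 1.

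By Proposition \ref{prop:formal}, $\cH(K\setminus\partial K)$ is then the space of sections over $K$ that agree with the zero section on $\partial K$. Exhausting $L$ by such $K$ and applying Theorem \ref{thm:main} and Corollary \ref{cor:MV} gives item 2. Taking for $K$ a closed disc of dimension $j\le p$ gives an acyclic map $\cP(K\setminus\partial K)\to\Omega^j\cS_m$. For $j=p$ this is item 3. The source is connected, so $\pi_j\cS_m=0$ for all $j\le p$. Finally, for $p\geq 1$ the group $\pi_1\Omega^p\cS_m$ is abelian, hence equal to $H_1(\cP(B))$.
\end{proof}

\subsection{Examples and particular cases}

{\bf All vector fields.} Let $\F=\mathfrak X(M)$, with $M$ connected of dimension $n$. The only leaf is $M$, and $\cS_m$ is the usual simplicial model of $\overline{B\Gamma}_n$ (see \cite{Nar}). Theorem \ref{thm:leaf} gives back \eqref{eq:MT}, together with Haefliger's theorem that $\overline{B\Gamma}_n$ is $n$-connected. For the Jacobi bundle of a contact manifold, it gives the contact theorem of \cite{Nar}, in acyclic form.

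\medskip\noindent
{\bf Finitely many leaves.} Suppose that $M$ has a finite filtration by closed subsets whose successive differences are embedded leaves. Then the plus construction of $\overline{B\Inn(\F)}$ is an iterated fibration with fibres $\Gamma_c(L;\cE_L)$, one for each leaf.

\begin{example}
Let $\F$ be the singular foliation of all vector fields tangent to a closed connected submanifold $L\subset M$ of positive codimension. This is the situation of the vector bundle example of \cite{LR}. Then $\overline{B\Inn(\F)}$ has the homology of the total space of a fibration
$$\Gamma_c\big(M\setminus L;\overline{B\Gamma}_n\big)\longrightarrow\cH(M)\longrightarrow\Gamma_c(L;\cE_L).$$
\end{example}

\medskip\noindent
{\bf Poisson manifolds.} Let $\fa$ be the sheaf of functions on a Poisson manifold $(M,\pi)$. For $U\subset M$ open, $\cP(U)$ classifies flat Hamiltonian connections whose Hamiltonians have compact support in $U$. Its definition involves the symplectic forms on the leaves, but its homology does not see the symplectic size or shape of $U$.

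\begin{corollary}
Let $\psi_t$ be the flow of $\pi^\sharp(\alpha_t)$, where $\alpha_t$ is any compactly supported time-dependent $1$-form, not necessarily closed. For every relatively compact open set $U$, the spaces $\cP(U)$ and $\cP(\psi_1(U))$ have weakly equivalent plus constructions. In particular they have the same homology.
\end{corollary}

\begin{proof}
Write $\pi^\sharp(\alpha_t)=\sum f_i(t,\cdot)\rho(a_i)$, a finite sum with compactly supported functions $a_i$. Apply Lemma \ref{lem:move} to $b=\sum f_i(t,\psi_t(\beta))\,a_i$. Then $\varphi_{\beta,t}(\beta)=\psi_t(\beta)$. Changing the base variable by $\psi_1$, we obtain isomorphisms $\cH(K)\simeq\cH(\psi_1(K))$ for $K=\overline U$ and $K=\overline U\setminus U$, compatible with restriction. They need not preserve the zero connection, but $\cH(\overline U\setminus U)$ is connected by Theorem \ref{thm:main}. So the homotopy fibres $\cH(U)$ and $\cH(\psi_1(U))$ are weakly equivalent, and Theorem \ref{thm:main} concludes the proof.
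\end{proof}

\end{document}
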